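\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,natbib}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Pm}{\mathcal P_m}
\newcommand{\Gc}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\xin}{x_{\rm in}}
\newcommand{\xout}{x_{\rm out}}
\newcommand{\np}{n_{\rm p}}

\begin{document}

\title{Sharp Convergence Rates of Optimal Transport Map Estimation under the Hypotheses of Brenier's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brenier's theorem provides an optimal transport (OT) map from any absolutely continuous distribution on $\RR^d$ to any other distribution, as long as both have finite second moments. The known convergence rates for estimating this map all require more. We show that nothing more is needed. For every such pair, the error of the ordinary plug-in estimator at a new observation is $O_P(n^{-1/(d+2)})$ when $d\ge3$, with an extra logarithmic factor when $d=2$. The exponent is optimal: for a Baire-generic source density, every estimator fails to improve it on a Baire-generic target density. With moments of any order $m>0$, the optimal exponent is $\min\{m/(2m+2d),\,1/4,\,1/d\}$. If the source density is locally bounded above and below, the exponent under second moments improves to $1/(d+1)$, and this is minimax optimal. The upper bounds rest on a truncated form of Kantorovich duality. The lower bounds come from an explicit construction in which undetectable fluctuations in the far tails displace nearly all of the mass in the bulk.
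\end{abstract}

\section{Introduction}

Let $P$ and $Q$ be probability measures on $\RR^d$. The \emph{Monge problem} asks for a map $T$ with $T_\#P=Q$ that minimizes $\int|x-T(x)|^2\,P(\mathrm dx)$. By the theorem of \citet{brenier}, there is a unique solution $T_0=\nabla\varphi_0$, with $\varphi_0$ convex, whenever
\begin{equation}\label{eq:brenier}
P\text{ is absolutely continuous},\qquad \EE_P|X|^2+\EE_Q|Y|^2<\infty .
\end{equation}
This \emph{OT map} is used to define multivariate ranks and quantiles and to align unpaired data. In such applications it must be estimated from samples; see the survey of \citet{survey}.

The statistical theory began with smooth maps. \citet{hr} found the minimax rates for strongly convex potentials on compact domains, and \citet{deb} and \citet{manole} analyzed plug-in estimators. For bi-Lipschitz maps and $d\ge3$ the error is of order $n^{-1/d}$. \citet{divol} allowed unbounded supports under a Poincar\'e inequality. \citet{dlx} set the goal of closing the gap between this theory and \eqref{eq:brenier}. They obtained rates with slightly more than two moments, assuming that $\varphi_0$ is $C^2$, has a polynomially bounded Hessian, and is well approximated by a function class of small entropy. These conditions concern the unknown map, and they exclude every discontinuous one.

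Much less is known without regularity. \citet{segers} proved consistency, with no rate. Rates can be derived from quantitative stability of OT maps, developed by \citet{dm}, \citet{merigot}, \citet{ford}, \citet{ww} and \citet{ruan}. These results need integrability of the density beyond $L^1$ and more than two moments, and the examples of \citet{letrouit} and \citet{ruan} show that uniform stability can fail otherwise. The closest statistical result is that of \citet{cpp}. For compact supports and a bounded source density, they bound the $L^1(P)$ error of the plug-in estimator by roughly $n^{-1/(4d)}$. We know of no earlier rate under \eqref{eq:brenier} alone.

The loss has to be chosen with some care. Replace $Q$ by $(1-\epsilon)Q+\epsilon\delta_y$, where $\epsilon|y|^2=1$ and $\epsilon\ll1/n$. The two targets cannot be told apart, yet their OT maps differ by about $1$ or more in $L^2(P)$. So second moments give no uniform $L^2(P)$ rate, even on the line. We study instead the distribution of the error $|\hat T(X)-T_0(X)|$ at a new observation $X\sim P$. For this loss the problem has a complete answer.

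\subsection*{Main Contributions}

\begin{enumerate}
\item \textbf{A Rate under Brenier's Hypotheses Alone.} Theorem \ref{thm:upper} shows that the plug-in estimator converges at rate $n^{-1/(d+2)}$ for every pair satisfying \eqref{eq:brenier}, up to a logarithm when $d=2$. It needs no tuning, and nothing is assumed about the map or the supports. The bound is non-asymptotic and covers moments of every order $m>0$.

\item \textbf{Optimality for Generic Distributions.} Theorem \ref{thm:lower} shows that no estimator has a better exponent, for any $d\ge2$ and $m>0$, even if it knows $P$. The bad distributions do not depend on $n$, and they are generic in the sense of Baire.

\item \textbf{The Sharp Rate for Locally Bounded Densities.} Theorem \ref{thm:local} improves the rate under second moments to $n^{-1/(d+1)}$ on any region where the density of $P$ is bounded above and below. It also shows that this exponent is minimax optimal. Heavy tails therefore slow down estimation even in the center of the distribution.
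\end{enumerate}

\subsection*{Organization}

Section \ref{sec:prelim} lists the classical results that we use. Section \ref{sec:main} states the main theorems, and Section \ref{sec:dual} presents the inequality behind the upper bounds. Section \ref{sec:concl} concludes. The upper bounds are proved in Appendix \ref{app:upper} and the lower bounds in Appendix \ref{app:lower}.

\subsection*{Notations}

Throughout, $d\ge2$, $|\cdot|$ is the Euclidean norm, and $B(x,r)$ is a closed ball. For a convex function $\varphi$, we write $\varphi^*(y)=\sup_x\{x\cdot y-\varphi(x)\}$, and $\partial\varphi$ is its subdifferential. The samples are $X_1,\dots,X_n$, i.i.d.\ from $P$, and $Y_1,\dots,Y_N$, i.i.d.\ from $Q$, with empirical measures $\PP_n$ and $\QQ_N$. The two samples may depend on each other. The symbol $\Pr$ refers to the samples and an independent $X\sim P$. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ if also $b\lesssim a$.

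\section{Preliminaries}\label{sec:prelim}

\subsection{The Brenier--McCann Theorem}

\begin{theorem}[\citealp{brenier,mccann95,mccann97}]\label{thm:bm}
Let $P$ have a density $p$ and let $Q$ be any probability measure. There is a convex function $\varphi_0$ whose gradient $T_0=T_{P,Q}$ pushes $P$ to $Q$, and $(\mathrm{id},T_0)_\#P$ is the only coupling of $P$ and $Q$ with cyclically monotone support. Under \eqref{eq:brenier}, $T_0$ solves the Monge problem. If $Q$ has a density $q$, then $p=q(T_0)\det\nabla^2\varphi_0$ holds $P$-a.e., where $\nabla^2\varphi_0$ is the Alexandrov Hessian.
\end{theorem}

We call $T_0$ the OT map even when second moments are infinite. We also use two standard facts. A compactly supported coupling is optimal if and only if it is cyclically monotone. Weak limits of cyclically monotone couplings are cyclically monotone; consequently $T_{P,Q_i}\to T_{P,Q}$ in $P$-probability when $Q_i\to Q$ weakly.

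\subsection{Entropy of Convex Functions}

\begin{theorem}[\citealp{bronshtein}; see also \citealp{gs}]\label{thm:bron}
For $0<\eta\le1$, the convex $1$-Lipschitz functions $[-1,1]^d\to[-1,1]$ can be covered by $\exp(C_d\,\eta^{-d/2})$ balls of radius $\eta$ in the uniform norm.
\end{theorem}

\section{Main Results}\label{sec:main}

\subsection{Overview of the Plug-in Estimator}

Let $\hat\varphi$ be any minimizer of $\PP_n\varphi+\QQ_N\varphi^*$ over lower semicontinuous convex functions, chosen measurably. One such minimizer is a maximum of $N$ affine functions, read off from the dual solution of the discrete OT problem. Let $\hat T(x)$ be any element of $\partial\hat\varphi(x)$, and $0$ if this set is empty. We use only one property: some coupling of $\PP_n$ and $\QQ_N$ is supported on the graph of $\partial\hat\varphi$.

For $m>0$, define
\begin{equation}\label{eq:kappa}
\kappa=\min\Bigl\{\frac{m}{2(m+d)},\ \frac14,\ \frac1d\Bigr\},\qquad
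\varepsilon(\nu)=\nu^{-\kappa}(\log\nu)^{\beta}\quad(\nu\ge2).
\end{equation}
The first entry is the minimum exactly when $m\le m_*$, where $m_*=d$ for $d\le4$ and $m_*=2d/(d-2)$ for $d\ge4$. The logarithm appears only in borderline cases: $\beta=\frac12\one\{m=m_*\}+\frac12\one\{d=4,\,m\ge4\}$. For $m=2$ we have $\kappa=1/(d+2)$, with $\beta=0$ if $d\ge3$ and $\beta=1/2$ if $d=2$. Table \ref{tab} compares our results with earlier ones.

\begin{table}[ht]
\centering\footnotesize
\begin{tabular}{l|lll|l}
\hline
 & Density of $P$ & Tails & OT map & Error\\ \hline
\citet{hr} & bounded & compact & bi-Lipschitz & $n^{-1/d}$ in $L^2$\\
\citet{dlx} & any & $m>2$ & $C^1$, small class & class-dependent\\
\citet{cpp} & bounded & compact & any & $n^{-1/(4d)}$ in $L^1$\\
Theorem \ref{thm:upper} & any & $m=2$ & any & $O_P(n^{-1/(d+2)})$\\
Theorem \ref{thm:local} & a.e.\ continuous & $m=2$ & any & $O_P(n^{-1/(d+1)})$\\ \hline
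\end{tabular}
\caption{Assumptions and rates for $n=N$ and $d\ge3$. Logarithms in earlier results are omitted.}\label{tab}
\end{table}

\subsection{General Distributions}

\begin{theorem}\label{thm:upper}
Let $P$ have a density $p$, and let $M_m=\EE_P|X|^m+\EE_Q|Y|^m$ be finite for some $m>0$. For all $n,N\ge2$, $\Lambda>0$ and $0<t\le r$,
\begin{equation}\label{eq:upper}
\Pr\bigl(|\hat T(X)-T_0(X)|>t\bigr)\le \frac{M_m}{r^m}+P(p>\Lambda)+C_{d,m}\,\Lambda^{1/2}r^{1+d/2}\,\frac{\varepsilon(n\wedge N)}{t}.
\end{equation}
In particular, $|\hat T(X)-T_0(X)|=O_P\bigl(\varepsilon(n\wedge N)\bigr)$.
\end{theorem}

\begin{remark}[Comments to Theorem \ref{thm:upper}]
The bound is uniform over all pairs with bounded $m$-th moments and uniformly integrable source densities. The target may be singular or discrete. For $d\ge5$ and $m>2d/(d-2)$ the rate is $n^{-1/d}$, the same as for bi-Lipschitz maps on a cube. The proof also covers the semi-discrete estimators, in which $P$ or $Q$ is known.
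\end{remark}

\subsection{Optimality for Generic Distributions}

For a signed measure, put $\|\mu\|=\int(1+|x|^m)\dd|\mu|$. Let $\Pm$ be the set of absolutely continuous probability measures with finite $m$-th moment. With this norm it is a complete separable metric space. A property holds for \emph{generic} $P$ if it holds on a countable intersection of open dense subsets of $\Pm$; such a set is dense by Baire's theorem.

An \emph{estimator} $\tilde T_n(x)$ is any measurable function of $x$ and $Y_1,\dots,Y_n$. It may depend on $P$ and on independent randomness, so two-sample estimators are included.

\begin{theorem}\label{thm:lower}
Let $m>0$. For generic $P\in\Pm$ the following holds. For every sequence of estimators $(\tilde T_n)$, a generic $Q\in\Pm$ satisfies
\[
\liminf_{n\to\infty}\ \Pr\bigl(|\tilde T_n(X)-T_{P,Q}(X)|\le n^{-a}\bigr)=0\qquad\text{for every }a>\kappa .
\]
\end{theorem}

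\begin{remark}[Comments to Theorem \ref{thm:lower}]
For the plug-in estimator and $a<\kappa$, the same probability tends to $1$ for every pair. So $\kappa$ is the exact exponent. Since $\kappa\to0$ as $m\to0$, no polynomial rate holds without moments.

The first entry of \eqref{eq:kappa} arises as follows. The tail can hold mass $J\approx R^{-m}$ at distance $R$, spread over about $R^d$ unit cells. Each cell has a surplus or a deficit of target mass. When $n\ll R^{m+d}$, the total surplus cannot be estimated. We arrange that this surplus reaches the deficits only by passing through a channel of width about $J^{1/2}$ that fills the bulk. It then displaces almost all of the mass by about $J^{1/2}\approx n^{-m/(2m+2d)}$.

The channel is a finite version of the curve of positive area of \citet{osgood}, and its potential resembles the example of \citet{whitney}. The surplus is hidden by moment matching, a method due to \citet{lns}; see also \citet{cailow}.
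\end{remark}

\subsection{Locally Bounded Densities}

Let $K=[-\frac14,\frac14]^d$. For $c>0$, let $\mathcal C(c)$ be the class of pairs $(P,Q)$ such that $M_m\le1/c$ and $P$ has a density with $c\le p\le1/c$ on $2K$. Put
\[
\kappa'=\frac{2\kappa}{1+d\kappa}.
\]
For $m\le m_*$ this equals $2m/(2m+2d+md)$. For $m=2$ it equals $1/(d+1)$.

\begin{theorem}\label{thm:local}
\textbf{(i).} Let $(P,Q)\in\mathcal C(c)$ and $n\le N$. If $0<\lambda\le1$ and $n\lambda^{d/2}\ge2$, then
\[
\Pr\bigl(X\in K,\ |\hat T(X)-T_0(X)|>\lambda\bigr)\le C_{d,m,c}\ \lambda^{-1/2}\,\varepsilon(n\lambda^{d/2}).
\]
Consequently, $|\hat T(X)-T_0(X)|=O_P\bigl(n^{-\kappa'}(\log n)^{2\beta}\bigr)$ whenever $M_m<\infty$ and $P$ has an almost everywhere continuous density.

\textbf{(ii).} There is $c=c(d,m)>0$ such that, for every $a>2m/(2m+2d+md)$,
\[
\liminf_{n\to\infty}\ \inf_{\tilde T_n}\ \sup_{(P,Q)\in\mathcal C(c)}\Pr\bigl(X\in K,\ |\tilde T_n(X)-T_0(X)|>n^{-a}\bigr)>0 .
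\]
\end{theorem}

\begin{remark}[Comments to Theorem \ref{thm:local}]
The two parts match for $m\le m_*$, which includes $m=2$ in every dimension. The gain over Theorem \ref{thm:upper} comes from the Poincar\'e inequality on a single cube, and no global inequality is needed. In the examples that prove (ii), both distributions are uniform on a neighborhood of $K$. The whole difficulty comes from the tails.
\end{remark}

\section{A Truncated Duality Inequality}\label{sec:dual}

The usual analysis bounds the excess semi-dual risk by empirical processes indexed by $\hat\varphi$ and $\hat\varphi^*$. These functions can grow quadratically, so under \eqref{eq:brenier} the processes can converge arbitrarily slowly. We compose the potentials with a bounded increasing function before integrating. The tails then enter only through their mass and their entropy.

Fix $r>0$. Split the set where $\varphi_0$ is differentiable into the shells
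\[
S_0=\{|x|\vee|T_0(x)|\le r\},\qquad S_k=\{2^{k-1}r<|x|\vee|T_0(x)|\le2^kr\}\quad(k\ge1),
\]
and put $w_k=P(S_k)$ and $R_k=2^{k+1}r$. Define
\[
\Delta(\nu)=\sum_{k\ge0}w_k\,\rho\bigl(\nu w_k2^{-kd}\bigr).
\]
Here $\rho(t)=1$ for $t\le1$. For $t\ge1$, $\rho(t)$ equals $t^{-1/2}$ if $d\le3$, $t^{-1/2}(1+\frac12\log t)$ if $d=4$, and $t^{-2/d}$ if $d\ge5$. Note that $\rho(t)$ is nonincreasing and $t\rho(t)$ is nondecreasing.

After enlarging the probability space, write $Y_j=T_0(X_j')$ with $X'_1,\dots,X'_N$ i.i.d.\ from $P$. Let $\mathcal A$ be the event that some $X_j'$ lies in $S_0$. On $\mathcal A$, the functions
\[
f_k(x)=\sup_{|y|\le R_k}\{x\cdot y-\hat\varphi^*(y)\},\qquad g_k(y)=\sup_{|x|\le R_k}\{x\cdot y-f_k(x)\}
\]
are finite, convex and $R_k$-Lipschitz. For $x\in S_k$, set
\[
U(x)=f_k(x)-\varphi_0(x),\qquad V(x)=\varphi_0^*(T_0x)-g_k(T_0x),\qquad G=U-V .
\]
Finally, let $F_{c,\lambda}(t)=\min\{1,(t-c)_+/\lambda\}$.

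\begin{proposition}\label{prop:dual}
We have $G\ge0$. For $0<\lambda\le16r^2$, with no moment assumption,
\[
\EE\Bigl[\one_{\mathcal A}\sup_{c\in\RR}\int\bigl(F_{c,\lambda}(U)-F_{c,\lambda}(V)\bigr)\dd P\Bigr]\le C_d\,\Delta\Bigl((n\wedge N)\bigl(\tfrac{\lambda}{16r^2}\bigr)^{d/2}\Bigr).
\]
\end{proposition}

\begin{lemma}\label{lem:grad}
Let $0<h\le r$. On $\mathcal A$ there is a function $o_h\ge0$ with $\int_{B(0,r)}o_h\dd x\le C_dr^dh$ such that, almost everywhere on $S_0$,
\[
|\hat T-T_0|\wedge r\le|\nabla f_0-T_0|\le dG/h+o_h .
\]
\end{lemma}

\begin{remark}[Comments to Proposition \ref{prop:dual} and Lemma \ref{lem:grad}]
Testing with truncations is the method of \citet{bg} for elliptic equations with measure data. \citet{sh} decomposed couplings into shells to study the OT cost, and \citet{chizat} applied Theorem \ref{thm:bron} to that cost. The restricted conjugates resemble the sieve of \citet{dlx}, but they appear only in the analysis. Lemma \ref{lem:grad} is an elementary form of the estimates of \citet{cdm}, \citet{merigot} and \citet{cpp}.
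\end{remark}

\section{Conclusion}\label{sec:concl}

The hypotheses under which the OT map exists are enough to estimate it at a polynomial rate, and the plug-in estimator attains the best exponent. Compared with bi-Lipschitz maps on a cube, the price of full generality is that $d$ becomes $d+2$, or $d+1$ for a continuous source density. Our lower bounds identify exponents only, so they leave open the exact logarithmic factors. We also leave open whether $\kappa'$ is optimal when $d\le3$ and $m>d$.

\appendix

\section{Proofs of the Upper Bounds}\label{app:upper}

\subsection{Proof of Proposition \ref{prop:dual}}

\emph{Step 1: two pointwise inequalities.} For $x\in S_k$, Fenchel's equality for $\varphi_0$ gives
\begin{equation}\label{eq:G}
G(x)=f_k(x)+g_k(T_0x)-x\cdot T_0x=\sup_{|x'|\le R_k}\{(x'-x)\cdot T_0x-f_k(x')+f_k(x)\}\ge0 .
\end{equation}
By their definitions, $f_k\le\hat\varphi$ everywhere and $g_k\le\hat\varphi^*$ on $B(0,R_k)$. Suppose that $Y_j\in\partial\hat\varphi(X_i)$, where $X_i\in S_k$ and $X_j'\in S_l$. The indices $k$ and $l$ need not agree. Then
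\[
U(X_i)-V(X_j')\le\hat\varphi(X_i)+\hat\varphi^*(Y_j)-\varphi_0(X_i)-\varphi_0^*(Y_j)\le X_i\cdot Y_j-X_i\cdot Y_j=0 .
\]
Let $\PP_N'$ be the empirical measure of the $X_j'$, and let $F=F_{c,\lambda}$. Integrating against the empirical optimal coupling gives $\PP_nF(U)\le\PP'_NF(V)$. Hence
\begin{equation}\label{eq:basic}
\int\bigl(F(U)-F(V)\bigr)\dd P\le\sum_{k\ge0}\Bigl\{(P-\PP_n)\bigl[\one_{S_k}F(U)\bigr]+(\PP_N'-P)\bigl[\one_{S_k}F(V)\bigr]\Bigr\}.
\end{equation}

\emph{Step 2: one shell.} The function $\one_{S_k}F(U)$ belongs to the deterministic class
\[
\mathcal H_k=\{\one_{S_k}F_{0,\lambda}(f-\varphi_0):f\text{ convex and }R_k\text{-Lipschitz}\}.
\]
Fix $x_k\in S_k$. On $S_k$, both $f$ and $\varphi_0$ oscillate by at most $R_k^2$, and $\lambda\le4R_k^2$. So a member of $\mathcal H_k$ equals $0$ or $\one_{S_k}$ unless $|f(x_k)-\varphi_0(x_k)|\le6R_k^2$. By Theorem \ref{thm:bron} and scaling, the uniform entropy of $\mathcal H_k$ at scale $\eta\le1$ is at most $D_k\eta^{-d/2}$, where $D_k=C_d(R_k^2/\lambda)^{d/2}\ge1$.

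Apply symmetrization, and then Dudley's bound conditionally on the sample. Only the observations in $S_k$ contribute, and their expected number is $nw_k$. For any $a\in[0,1]$ this gives
\[
\EE\sup_{h\in\mathcal H_k}|(\PP_n-P)h|\lesssim aw_k+\sqrt{\frac{w_kD_k}{n}}\int_a^1\eta^{-d/4}\dd\eta .
\]
Let $t=nw_k/D_k$. Take $a=1$ if $t\le1$. Otherwise take $a=0$ for $d\le3$ and $a=t^{-2/d}$ for $d\ge4$. The bound becomes $C_dw_k\rho(t)$.

The functions $\one_{S_k}F(V)$ are treated in the same way, as functions of $y=T_0x$, because $\varphi_0^*$ oscillates by at most $R_k^2$ on $T_0(S_k)$. Summing over $k$ in \eqref{eq:basic} completes the proof. \qed

\subsection{Proof of Lemma \ref{lem:grad}}

Let $f_0$ be differentiable at $x\in S_0$. Then $\nabla f_0(x)$ is the unique maximizer over $B(0,2r)$ of the concave function $y\mapsto x\cdot y-\hat\varphi^*(y)$. If $|\nabla f_0(x)-T_0x|<r$, this maximizer is interior. It is then the unique global maximizer, so $\hat T(x)=\nabla f_0(x)$. This proves the first inequality.

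Put $\delta_i(x)=f_0(x+he_i)+f_0(x-he_i)-2f_0(x)$. By convexity,
\[
f_0(x\pm he_i)-f_0(x)\mp h\,\partial_if_0(x)\le\delta_i(x).
\]
Taking $x'=x\pm he_i$ in \eqref{eq:G} gives $h\,|(T_0x)_i-\partial_if_0(x)|\le G(x)+\delta_i(x)$. The integral of $\delta_i$ over $x_i\in[-r,r]$ telescopes, and it is at most $4rh^2$ because $f_0$ is $2r$-Lipschitz. So $o_h=h^{-1}\sum_i\delta_i$ has the required properties. \qed

\subsection{Proof of Theorem \ref{thm:upper}}

We may assume $M_m\le r^m$, since otherwise \eqref{eq:upper} is trivial. Then $w_k\le2^m2^{-mk}$, so
\[
\Delta(\nu)\lesssim\sum_{k\ge0}2^{-mk}\rho\bigl(\nu2^{-(m+d)k}\bigr).
\]
The terms with $2^{(m+d)k}\ge\nu$ sum to $O(\nu^{-m/(m+d)})$. The other terms form a geometric sequence, with an additional logarithmic weight when $d=4$. Their sum is dominated by the last term if $m<m_*$ and by the first if $m>m_*$. If $m=m_*$, the ratio is $1$ and there are $O(\log\nu)$ terms. In all cases
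\begin{equation}\label{eq:Delta}
\Delta(\nu)\le C_{d,m}\,\varepsilon(\nu)^2\qquad(\nu\ge2).
\end{equation}

Write $\Delta=\Delta(n\wedge N)$. On $S_0$ the function $U$ oscillates by at most $6r^2$, and $G\le9r^2$ by \eqref{eq:G}. So for $\lambda=16r^2$ and a suitable $c$, we have $F_{c,\lambda}(U)-F_{c,\lambda}(V)=G/\lambda$ on $S_0$. Outside $S_0$ this difference is nonnegative. Proposition \ref{prop:dual} therefore gives $\EE[\one_{\mathcal A}\int_{S_0}G\dd P]\lesssim r^2\Delta$. Also
\begin{equation}\label{eq:A}
w_0\Pr(\mathcal A^c)\le w_0e^{-Nw_0}\le w_0\rho(Nw_0)\le\Delta .
\end{equation}
Let $S=S_0\cap\{p\le\Lambda\}$. By Lemma \ref{lem:grad},
\[
\EE\int_S|\hat T-T_0|\wedge r\dd P\lesssim\frac{r^2\Delta}{h}+\Lambda r^dh+r\min\{\Delta,\Lambda r^d\}.
\]
If $\Delta\le\Lambda r^d$, take $h=r(\Delta/\Lambda r^d)^{1/2}$. The right side is then at most $Cr(\Lambda r^d\Delta)^{1/2}$. If $\Delta>\Lambda r^d$, the same bound holds because $P(S)\lesssim\Lambda r^d$. Markov's inequality and \eqref{eq:Delta} give \eqref{eq:upper}.

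For the $O_P$ statement, choose $r$ and $\Lambda$ so that the first two terms are small, and let $t$ be a large multiple of $\varepsilon(n\wedge N)$. \qed

\subsection{Proof of Theorem \ref{thm:local} (i)}

Constants here depend on $d$, $m$ and $c$. Let $x\in K$ and $y=T_0x\ne0$. For $x'$ in the ball $B(x+y/(8|y|),1/16)\subset2K$, monotonicity gives $T_0x'\cdot(x'-x)\ge|y|/16$. Hence $|T_0x'|\ge|y|/3$ on this ball, and the moment bound forces $|y|\le C$. We can therefore fix $r=r(d,m,c)\ge1$ such that $M_m\le r^m$ and $K\subset S_0$ up to a null set.

Work on $\mathcal A$. The function $U=f_0-\varphi_0$ is Lipschitz on $K$, with $\nabla U=\nabla f_0-T_0$ and $|\nabla U|\le3r$. Let $u_0$ be its Lebesgue median on $K$, and let $W=\{x\in K:|U-u_0|<\lambda\}$. With $F=F_{u_0-2\lambda,\,3\lambda}$, we have
\[
G\wedge\lambda\le3\lambda\bigl(F(U)-F(V)\bigr)\qquad\text{on }W .
\]
Put $Z=\int(F(U)-F(V))\dd P$ and $\varepsilon=\varepsilon(n\lambda^{d/2})$. Proposition \ref{prop:dual} and \eqref{eq:Delta} give $\EE[\one_{\mathcal A}Z]\lesssim\varepsilon^2$.

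For $h\le\lambda$, Lemma \ref{lem:grad} and $|\nabla U|\le3r$ give $|\nabla U|\lesssim(G\wedge\lambda)/h+o_h$. Since $p\ge c$ on $K$,
\[
\int_W|\nabla U|\dd x\lesssim\lambda Z/h+h .
\]
Apply the $L^1$ Poincar\'e inequality on $K$ to the truncation of $U-u_0$ at $\pm\lambda$, which has median $0$. It gives $\lambda\,\mathrm{vol}(K\setminus W)\lesssim\int_W|\nabla U|\dd x$. Together with Markov's inequality on $W$, this yields
\[
\mathrm{vol}\{x\in K:|\nabla U|\ge\lambda\}\lesssim Z/h+h/\lambda .
\]
We may assume $\varepsilon^2\le\lambda$, and we take $h=\varepsilon\lambda^{1/2}$. Where $|\nabla U|<\lambda$, Lemma \ref{lem:grad} gives $|\hat T-T_0|<\lambda$. The stated bound follows from $p\le1/c$ and \eqref{eq:A}.

For $\lambda=tn^{-\kappa'}(\log n)^{2\beta}$ with fixed $t\ge1$ and large $n$, the bound is $O(t^{-1/2})$. If $p$ is continuous almost everywhere, then $P$-almost every point is the center of a cube on which $p$ is bounded above and below. Finitely many of the concentric half-size cubes cover all but an arbitrarily small mass. Applying the bound to each, after an affine rescaling, proves the $O_P$ statement. \qed

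\section{Proofs of the Lower Bounds}\label{app:lower}

Section \ref{sec:hard} reduces Theorem \ref{thm:lower} to a finite construction near a given pair, and Section \ref{sec:base} simplifies that pair. Section \ref{sec:channel} builds a channel in the bulk that turns a flow $J$ into a displacement of about $J^{1/2}$. Section \ref{sec:network} builds a network in the tails that produces a flow of undetectable size. The last two sections combine these parts.

\subsection{Hard Families}\label{sec:hard}

Consider a probability measure $P$, a finite family of probability measures $(Q_\omega)$, and a prior on $\omega$. The measures may be singular. We call the family \emph{$(n,t,\delta)$-hard on a closed set $K$} if there are continuous maps $\tau_\omega:\RR^d\to\RR^d$ such that
\begin{equation}\label{eq:hard}
\EE_\omega\sup_\pi\ \pi\{x\in K,\ |y-\tau_\omega(x)|\ge t\}+\int_K\Psi\dd P<\delta .
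\end{equation}
The supremum runs over cyclically monotone couplings of $P$ and $Q_\omega$, and
\[
\Psi(x)=\sup_{\tilde y}\ \Pr\bigl(|\tilde y(Y_1,\dots,Y_n)-\tau_\omega(x)|\le2t\bigr),
\]
where $\omega$ is drawn from the prior and the $Y_j$ from $Q_\omega$. When $K=\RR^d$ we omit it.

\begin{lemma}\label{lem:hard}
Suppose that the family is $(n,t,\delta)$-hard on $K$.

\textbf{(i).} If $P$ is absolutely continuous, then for each estimator there is an $\omega$ with $\Pr(X\in K,\ |\tilde T_n(X)-T_{P,Q_\omega}(X)|\le t)<\delta$.

\textbf{(ii).} The family stays hard if $P$ is replaced by a measure weakly close to it. It also stays hard if, in addition, every $Q_\omega$ is convolved with the uniform law on one sufficiently small ball.
\end{lemma}

\begin{proof}
On the event in (i), either $|T_{P,Q_\omega}-\tau_\omega|\ge t$ or $|\tilde T_n-\tau_\omega|\le2t$ at $X$. Averaging over $\omega$ proves (i).

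The first term of \eqref{eq:hard} is upper semicontinuous under weak convergence of the marginals, because the set is closed and cyclical monotonicity passes to the limit. The function $\Psi$ is upper semicontinuous. Indeed, there are finitely many subfamilies of the $\tau_\omega(x)$, and fitting into a ball of radius $2t$ is a closed condition on $x$. Finally, adding independent noise to the data cannot increase $\Psi$.
\end{proof}

\begin{proposition}\label{prop:hard}
Let $P_0,Q_0\in\Pm$, $a>\kappa$ and $\delta>0$. For infinitely many $n$ there is an $(n,t,\delta)$-hard family with $t\ge n^{-a}$, $\|P-P_0\|<\delta$, and $\|Q_\omega-Q_0\|<\delta$ for all $\omega$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:lower} from Proposition \ref{prop:hard}]
Let $(Q^i)$ be a dense sequence in $\Pm$. Let $O_{i,l}$ be the set of $P\in\Pm$ that belong to an $(n,t,1/l)$-hard family with $n\ge l$, $t\ge n^{-\kappa-1/l}$, and all targets in $\Pm$ within distance $1/l$ of $Q^i$. By Lemma \ref{lem:hard} (ii), $O_{i,l}$ is open. It is also dense: take a family from Proposition \ref{prop:hard} and convolve all of its measures with the uniform law on a small ball.

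Fix $P\in\bigcap_{i,l}O_{i,l}$ and a sequence of estimators. Let $O_l'$ be the set of $Q\in\Pm$ such that, for some $n\ge l$,
\[
\Pr\bigl(|\tilde T_n(X)-T_{P,Q}(X)|\le n^{-\kappa-1/l}\bigr)<1/l .
\]
This set is open, because $Q^{\otimes n}$ is continuous in total variation and $T_{P,Q}$ is continuous in $P$-probability. By Lemma \ref{lem:hard} (i), it contains a point within $1/l'$ of $Q^i$ for every $i$ and every $l'\ge l$. So it is dense. Every $Q\in\bigcap_lO'_l$ satisfies the conclusion of the theorem.
\end{proof}

\subsection{Base Pairs}\label{sec:base}

Call $(P_0,Q_0)$ a \emph{base pair} if $Q_0=(\nabla\varphi)_\#P_0$ and the following conditions hold.
\begin{itemize}
\item The function $\varphi$ is smooth, its Hessian is bounded above and below, and $\varphi-|x|^2/2$ is constant outside a bounded set.
\item The density of $P_0$ is a positive constant on each of finitely many disjoint closed parallelepipeds $E_1,\dots,E_{i_0}$, and is zero elsewhere.
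\item Near $E_i$, the function $\varphi$ is quadratic, and $E_i$ is a cube for the inner product given by its Hessian.
\end{itemize}

\begin{lemma}\label{lem:base}
Base pairs are dense in $\Pm\times\Pm$.
\end{lemma}

\begin{proof}
Take $P,Q\in\Pm$. Conditioning the optimal coupling on $S_0$ for large $r$, we may assume that both supports are bounded and that $\varphi_0$ is Lipschitz on $\RR^d$.

Suppose that $\psi_j$ are smooth and strongly convex, with $\nabla\psi_j\to\nabla\varphi_0$ and $\nabla^2\psi_j\to\nabla^2\varphi_0$ almost everywhere. Let $q_j$ be the density of $(\nabla\psi_j)_\#P$. For continuous $\tilde q\ge0$, dominated convergence and Theorem \ref{thm:bm} give
\[
\int q_j\wedge\tilde q=\int p\wedge\bigl(\tilde q(\nabla\psi_j)\det\nabla^2\psi_j\bigr)\ \longrightarrow\ \int p\wedge\bigl(\tilde q(T_0)\det\nabla^2\varphi_0\bigr)=\int q\wedge\tilde q .
\]
Letting $\tilde q\to q$ in $L^1$ shows that $q_j\to q$ in $L^1$.

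We may therefore replace $\varphi_0$ by a mollification plus $\epsilon|x|^2/2$, with $\epsilon$ small. Next take a smoothed maximum with $|x|^2/2-C$ for large $C$. This changes nothing near the support of $P$, and it gives a function $\varphi$ satisfying the first condition.

Cover the support of $P$ by a grid of small cubes. Using cutoffs, replace $\varphi$ by its second-order Taylor polynomial on a concentric subcube of each cube, of relative volume $1-\eta$. For fixed $\eta$, this change tends to $0$ in $C^2$ with the mesh, so the preceding argument applies again. Finally, approximate $P$ in $L^1$ by a step density on suitably shaped parallelepipeds inside these subcubes. The error is arbitrarily small when $\eta$ is small, and push-forward does not increase it.
\end{proof}

It suffices to prove Proposition \ref{prop:hard} for a base pair. After a common dilation of both spaces, we may assume that the $E_i$ lie in the \emph{inner cube} $(-\frac12,\frac12)^d$, and that $\varphi-|x|^2/2$ is constant outside it. We describe a target point $y$ by $x'=(\nabla\varphi)^{-1}(y)$. The transport problem then has the equivalent cost
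\[
D(x,x')=\varphi(x)-\varphi(x')-\nabla\varphi(x')\cdot(x-x')\asymp|x-x'|^2 .
\]
If both points are outside the inner cube, then $D(x,x')=|x-x'|^2/2$. Also, $D(x,\cdot)$ increases along rays from $x$.

For functions $u$ and $b$, define the \emph{slack}
\[
\Gamma(x,x')=D(x,x')-u(x')+b(x).
\]
An optimal coupling minimizes $\int\Gamma$ among couplings with the same marginals. This lets us locate optimal couplings without computing them.

\subsection{A Channel in the Bulk}\label{sec:channel}

\begin{lemma}\label{lem:path}
For each integer $L\ge1$ there is a self-avoiding lattice path $z_0,\dots,z_{\mathsf N}$ in a square $[0,\mathsf S]^2$, from $(0,0)$ to $(\mathsf S,\mathsf S)$, such that
\[
|i-i'|\le CL^4|z_i-z_{i'}|^2\qquad\text{for all }i,i'.
\]
Moreover $\mathsf S\asymp L^23^L$, and as $L\to\infty$ we have $\mathsf N/\mathsf S^2\to1$ and the path has $o(\mathsf N)$ turns.
\end{lemma}

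\begin{proof}
At stage $0$, sweep the rows of a square of side $\mathsf S_0=2L^2$ in alternating directions. At stage $l+1$, arrange nine reflected copies of stage $l$ in a $3\times3$ array, with gaps of width $3^l$. Visit them row by row in alternating directions, as in Peano's curve. Join the exit corner of each block to the facing entrance corner of the next by a straight connector. Stop at stage $L$.

The side at stage $l$ is $\mathsf S_l=3^l(2L^2+2l/3)$. The final path has at least $9^L\mathsf S_0^2$ steps and $O(9^LL^2)$ turns. This gives the last sentence of the lemma.

We prove the inequality by induction, with constant $\Lambda=9(2L^2+L+1)^2$. It is clear at stage $0$. Stage $l+1$ has at most $\Lambda9^l$ steps, which settles pairs at distance at least $3^l$. A closer pair lies in one block, or in one connector, or in a connector and a block that meet at a point $z_k$. The first two cases are immediate. In the third, $(z_i-z_k)\cdot(z_{i'}-z_k)\le0$, so
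\[
|i-i'|\le\Lambda|z_i-z_k|^2+\Lambda|z_{i'}-z_k|^2\le\Lambda|z_i-z_{i'}|^2 .\qedhere
\]
\end{proof}

We now thicken the path. Fix $\eta\in(0,\frac12]$, and let $\gamma:[0,\mathsf N]\to\RR^2$ trace the path at unit speed. Let $\mathcal T$ be the set of integers $i$ such that $z_i$ is a turn or lies on the boundary of the square. Then $\#\mathcal T=o(\mathsf N)$. Put $\chi(t)=\min\{1,(\mathrm{dist}(t,\mathcal T)-1)_+\}$ and
\[
\Phi(t,\zeta_1)=\gamma(t)+\zeta_1\chi(t)\,\gamma'(t)^\perp,\qquad|\zeta_1|\le(1-\eta)/2 .
\]
This channel lies in the square and is pinched to a curve near $\mathcal T$. The map $\Phi$ is $2$-Lipschitz in $t$. Call $t$ \emph{good} if $\mathrm{dist}(t,\mathcal T)\ge3$. For $z=\Phi(t,\zeta_1)$ and $z'=\Phi(t',\zeta_1')$, we claim that
\begin{equation}\label{eq:channel}
\begin{aligned}
|t'-t|&\le\sqrt2\,|z'-z|+C_\eta L^4|z'-z|^2,\\
|t'-t-\gamma'(t)\cdot(z'-z)|&\le C_\eta L^4|z'-z|^2\qquad\text{if $t$ is good.}
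\end{aligned}
\end{equation}
If $|z'-z|\ge\eta$, both follow from Lemma \ref{lem:path} applied to the integers nearest to $t$ and $t'$. If $|z'-z|<\eta$, the lattice edges carrying $\gamma(t)$ and $\gamma(t')$ share a vertex, so they are equal or consecutive. If they are collinear, then $t'-t=\gamma'(t)\cdot(z'-z)$. If they form a turn, then $\chi$ vanishes on both, $t$ is not good, and $|t'-t|\le\sqrt2|z'-z|$. This proves the claim.

Let $\xin=-e_1$ and $\xout=e_1$. A \emph{circuit of capacity $\bar J$} consists of a compact set $Z\subset[-1,1]^d$ containing $\xin$ and $\xout$, a measure $\mu$ on $Z$, a compact subset $\Gc\subset Z$, and a continuous vector field $v$ on $\Gc$. For every $J\in[0,\bar J]$ we require functions $u:Z\to[0,\bar u]$ and $b\ge u$ such that:
\begin{itemize}
\item[(C1)] $u=0$ on $Z\cap\{x_1\le-\frac12\}$ and $u=\bar u$ on $Z\cap\{x_1\ge\frac12\}$;
\item[(C2)] $\Gamma(x,x')\ge c\,\one_\Gc(x)\,|x'-x-Jv(x)|^2$ on $Z\times Z$;
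\item[(C3)] some coupling of $\mu$ and $\mu-J\delta_{\xin}+J\delta_{\xout}$ has total slack at most $\mathsf E$.
\end{itemize}

\begin{lemma}\label{lem:circuit}
Fix a base pair and $\eta$. Let $\bar J\to0$ and $j=\bar J^{1/2}(\log1/\bar J)^{-5/2}$. There are circuits of capacity $\bar J$ such that, uniformly in $J$,
\[
\|\mu-P_0\|\le C_m\eta+o(1),\quad \mu(Z\setminus\Gc)=o(1),\quad \bar J|v|\asymp j,\quad\bar u=o(1),\quad\mathsf E=o(j^2),
\]
and $b-u\lesssim j^2$. The constant $c$ and the implied constants depend only on the base pair and $\eta$.
\end{lemma}

\begin{proof}
\emph{Step 1: geometry.} Let $L$ be the largest integer with $\bar JL^5\mathsf S^2\le1$, and put $\ell=1/\mathsf S$. Then $\bar J/\ell^2\asymp L^{-5}$ and $\bar J/\ell\asymp j$.

Write $E_i=A_i([0,1]^d)$, where $A_i$ is affine and $D(A_iz,A_iz')=\alpha_i|z-z'|^2/2$ near the unit cube. The \emph{entrance} and \emph{exit} of $E_i$ are the images of the faces $\{z_1=z_2=0\}$ and $\{z_1=z_2=1\}$.

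Choose disjoint polygonal arcs $W_0,\dots,W_{i_0}$. The arc $W_0$ joins $\xin$ to the entrance of $E_1$. The arc $W_i$ joins the exit of $E_i$ to the entrance of $E_{i+1}$, and $W_{i_0}$ ends at $\xout$. The arcs meet the parallelepipeds only at these endpoints. They stay in the inner cube, apart from two end segments on the first axis. They can be chosen one after another, since the sets already used never separate the cube. The $i$-th \emph{wire} is $W_i$ together with the faces it touches. The wires do not depend on $\bar J$.

For each label $\zeta=(\zeta_1,\zeta')$ with $|\zeta_1|\le(1-\eta)/2$ and $\zeta'\in[0,1]^{d-2}$, we define a curve $\Xi_\zeta$ from $\xin$ to $\xout$. It crosses $E_i$ along
\[
t\mapsto A_i\bigl(\ell\,\Phi(t,\zeta_1),\,\zeta'\bigr),\qquad0\le t\le\mathsf N,
\]
taking time $P_0(E_i)$, with $t$ affine in time. Between crossings it follows the wires, moving in straight lines inside the faces, at constant speed and taking time $\ell$ for each wire. The total time is $t_1=1+O(\ell)$. Extend $\Xi_\zeta$ as a constant before time $0$ and after time $t_1$. Its speed is $O(1/\ell)$.

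Let $Z$ be the union of these curves. Let $\mu$ be the image of Lebesgue measure on $[-\bar J,t_1]$ under $\Xi_\zeta$, averaged over uniform $\zeta$. Let $\Gc$ be the set of channel points with good $t$, and let $v$ be the velocity of the curves there. Then $\bar J|v|\asymp j$ and $\mu(Z\setminus\Gc)=o(1)$. On $\Gc\cap E_i$, the density of $\mu$ equals that of $P_0$ divided by $(1-\eta)\mathsf N\ell^2$. This gives the bound on $\|\mu-P_0\|$.

\emph{Step 2: the potential.} Let $u$ be constant on each wire, starting from $0$. Along the $i$-th channel, let it increase linearly in $t$, with slope $\alpha_i\ell^2J\mathsf N/P_0(E_i)\lesssim\bar J$. This is well defined by \eqref{eq:channel}. It satisfies (C1) with $\bar u\lesssim L^{-5}$. Put $g=Jv$. We claim that for $x,x'\in Z$,
\begin{align}
|u(x')-u(x)|&\le Cj\,|x'-x|+CL^{-1}|x'-x|^2,\label{eq:u1}\\
|u(x')-u(x)-g(x)\cdot\nabla^2\varphi(x)(x'-x)|&\le CL^{-1}|x'-x|^2\qquad\text{if }x\in\Gc.\label{eq:u2}
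\end{align}
For two points of the same channel, these are \eqref{eq:channel} after rescaling.

Suppose that $x$ is in the $i$-th channel and $x'$ is on an adjacent wire. A polygonal arc that meets a polytope only at its endpoint leaves it at a positive angle. So the shared face contains a point $x''$ with $|x-x''|\le C|x-x'|$. This point belongs to the channel and $u(x'')=u(x')$, which gives \eqref{eq:u1}. If $x\in\Gc$, then $|x-x'|\gtrsim\ell$. Since $j/\ell\asymp L^{-5}$, \eqref{eq:u1} then implies \eqref{eq:u2}.

All remaining pairs lie on one wire, where $u$ is constant, or are a fixed distance apart, where $\bar u\lesssim L^{-5}$ suffices. This proves the claim.

\emph{Step 3: the slack.} For a large constant $C_1$, define
\[
b=u+\tfrac12\,g\cdot\nabla^2\varphi\,g+C_1L^{-1}j^2\quad\text{on }\Gc,\qquad b=u+C_1j^2\quad\text{on }Z\setminus\Gc .
\]
For $x\notin\Gc$, \eqref{eq:u1} and $D\gtrsim|x'-x|^2$ give $\Gamma\ge0$. For $x\in\Gc\cap E_i$ and $x'$ in the neighborhood of $E_i$ where $\varphi$ is quadratic, \eqref{eq:u2} gives
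\[
\Gamma(x,x')=\tfrac12(x'-x-g)\cdot\nabla^2\varphi(x)\,(x'-x-g)+C_1L^{-1}j^2+O(L^{-1}|x'-x|^2).
\]
Since $|x'-x|^2\le2|x'-x-g|^2+Cj^2$, (C2) holds for such $x'$. For more distant $x'$ it follows from $\bar u=o(1)$.

For (C3), shift every curve by time $J$, so that $\Xi_\zeta(s)$ is sent to $\Xi_\zeta(s+J)$. This couples $\mu$ with $\mu-J\delta_{\xin}+J\delta_{\xout}$. A point of $\Gc$ moves by exactly $g$, with slack $O(j^2/L)$. Any other point moves by $O(j)$, with slack $O(j^2)$ by \eqref{eq:u1}. These other points have mass $o(1)$, so $\mathsf E=o(j^2)$.
\end{proof}

\subsection{A Network in the Tails}\label{sec:network}

\begin{lemma}\label{lem:network}
Fix an odd integer $M\ge3$ and put $\mathsf B=(5M+1)/2$. Let $0\le h_0<H$ be integers and $s=\mathsf B^{-h_0}$. There is a graph with straight edges and with vertices in $s\mathbb Z^d\cap B(0,C\mathsf B^{H-h_0})$. Its vertices are divided into \emph{left nodes}, \emph{right nodes}, and $M^{dH}-M^{dh_0}$ \emph{leaves}, and it has the following properties.

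\textbf{(i).} The point $\xin$ is a left node and $\xout$ is a right node. All other vertices are at distance at least $1$ from $[-1,1]^d$, and the open edges avoid this cube.

\textbf{(ii).} Each leaf is joined to $\xin$ through left nodes, and to $\xout$ through right nodes, by paths with at most $C_{M,d}H$ edges.

\textbf{(iii).} If $[y,y']$ is an edge and $z$ is a vertex or a point of $[-1,1]^d$, then
\[
(z-y)\cdot(z-y')\ge\min\{|z-y|^2,\ |z-y'|^2,\ 3s^2/4\}.
\]
\end{lemma}

\begin{proof}
The left and right \emph{ports} of a box are the centers of its two faces normal to $e_1$. Inside $[0,2\mathsf B]^d$, place $M^d$ \emph{children} $\prod_i[5k_i+2,5k_i+4]$, with $0\le k_i<M$. The \emph{left comb} consists of the following interior points of $\mathbb Z^d$, with the lattice edges among them:
\[
\{x_1\equiv1\bmod5,\ x_2\le2\mathsf B-2\}\cup\{x_2=1\}.
\]
The \emph{right comb} is defined in the same way from
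\[
\{x_1\equiv0\bmod5,\ x_2\ge2\}\cup\{x_2=2\mathsf B-1\}.
\]
The two combs are connected, disjoint, and avoid the children. Attach the left port of the big box and of each child to the left comb by one unit edge. Do the same on the right.

A box of level $h$ has side $2\mathsf B^hs$. Start from one box of level $H$ and repeat this pattern inside every box of positive level. Leave one box of level $h_0$ empty, and translate it to $[-1,1]^d$. The center of each remaining box of level $0$ is a leaf, joined by an edge to each of its two ports. Parts (i) and (ii) follow directly.

For (iii), an edge created in a box of level $h$ is an edge of a lattice of spacing $l=\mathsf B^{(h-1)_+}s$. The point $z$ lies in a closed box, possibly a single point, that has corners in this lattice and misses the open edge. Indeed, vertices of level at least $h$ are lattice points, and those of lower level lie in boxes of level $h-1$. The cube $[-1,1]^d$ either lies in a box of level $h-1$ or has its corners in the lattice.

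Choose coordinates with $y=0$ and $y'=le_1$. Then $(z-y)\cdot(z-y')=z_1(z_1-l)+|z_\perp|^2$. If $z_1\notin(0,l)$, this is at least $\min\{|z-y|^2,|z-y'|^2\}$. If $z_1\in(0,l)$, the box must miss the axis. Then $|z_\perp|\ge l$, and the expression is at least $3l^2/4$.
\end{proof}

We now attach this network to a circuit of capacity $\bar J$. Group the leaves into $\np$ pairs, and put $q=\bar J/\np$. Give each leaf $z$ a number $\xi_z\in[-1,1]$, with opposite values in each pair. For each leaf, choose paths as in (ii), one directed from the leaf to $\xin$ and one from $\xout$ to the leaf. Summing over the edges $e$ of all these paths, with multiplicity, define
\begin{equation}\label{eq:PQ}
P=\mu+q\sum_e\delta_{{\rm midpoint}(e)},\qquad
Q_\xi=(\nabla\varphi)_\#\mu+q\sum_e\delta_{{\rm tail}(e)}+q\sum_z\xi_z\delta_z .
\end{equation}
These measures have the same total mass, which does not depend on $\xi$. The leaf $z$ has target mass $q(1+\xi_z)$. The parts added to the circuit have norm $O(\bar JH\mathsf B^{m(H-h_0)})$. Put
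\[
J=q\sum_z(\xi_z)_+=q\sum_z(\xi_z)_-\le\bar J .
\]

\begin{lemma}\label{lem:glue}
Suppose that $\bar u\le s^2/8$, and that $\bar u$ and $\bar J|v|$ are small enough. Then every optimal coupling $\pi$ of $P$ and $Q_\xi$ satisfies
\[
\int_{x\in\Gc}\bigl|y-\nabla\varphi\bigl(x+Jv(x)\bigr)\bigr|^2\dd\pi\le C\,\mathsf E .
\]
Here $C$ and the smallness threshold depend only on $\varphi$ and the constant in (C2).
\end{lemma}

\begin{proof}
Extend $u$ by $0$ on left nodes and by $\bar u$ on right nodes. At a leaf $z$, put $u(z)=\bar u$ if $\xi_z>0$, and $u(z)=0$ otherwise. At the midpoint $x$ of an edge $[y,y']$, put
\[
b(x)=\max\{u(y),u(y')\}-|y-y'|^2/8 .
\]
By Lemma \ref{lem:network} (i), the bound (C2) extends to $x\in Z$ and $x'$ any vertex, with a smaller constant.

Next let $x$ be a midpoint and let $z$ be a vertex or a point of $Z$. If $z$ is outside the inner cube, then
\[
\Gamma(x,z)=\tfrac12(z-y)\cdot(z-y')+\max\{u(y),u(y')\}-u(z).
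\]
The first term is nonnegative by (iii). If $u(z)$ exceeds the maximum, then (i) and (C1) show that $z$ is at distance at least $s/2$ from $y$ and $y'$. The first term is then at least $s^2/8\ge\bar u$. If $z$ is in the inner cube, then $D(x,z)\ge D(x,z'')$, where $z''$ is the point at which the segment from $x$ to $z$ enters that cube. This point is at distance at least $1/2$ from every vertex, so the same estimate applies. Thus $\Gamma(x,z)\ge0$ in all cases.

It remains to find a coupling with small slack. Send each midpoint atom to the tail of its edge, with two exceptions. If $\xi_z<0$, divert mass $q|\xi_z|$ to the head on every edge of the path from $z$ to $\xin$. If $\xi_z>0$, divert mass $q\xi_z$ to the head on every edge of the path from $\xout$ to $z$. All of this mass goes to an endpoint where $u$ is maximal on its edge, so its slack is zero.

The result is the network part of $Q_\xi$, plus $J\delta_{\xin}-J\delta_{\xout}$. Adding the coupling from (C3) gives a coupling of $P$ and $Q_\xi$ with total slack at most $\mathsf E$. An optimal coupling has no more slack. The claim now follows from (C2), because $\nabla\varphi$ is Lipschitz.
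\end{proof}

\begin{lemma}\label{lem:moments}
For each $k$ there are finitely supported probability measures $\Pi_0,\Pi_1$ on $[-1,1]$ with the same first $k$ moments and with $\int|\xi|\dd\Pi_1>2\int|\xi|\dd\Pi_0$.
\end{lemma}

\begin{proof}
Fix $k+1$ distinct points of $[\frac12,1]$. By Vandermonde interpolation, for small $h>0$ they carry a signed measure $\sigma_h$ of total variation $O(h^2)$ such that $\delta_h+\delta_{-h}-2\delta_0+\sigma_h$ annihilates all polynomials of degree at most $k$. The positive and negative parts of this measure have equal mass. Their first absolute moments are at least $2h$ and $O(h^2)$, respectively. Normalize them.
\end{proof}

For $\theta\in[0,1]$, let $\Pi_\theta=(1-\theta)\Pi_0+\theta\Pi_1$ and $a_\theta=\int|\xi|\dd\Pi_\theta$. Given $\theta$, draw the value of $\xi$ at one leaf of each pair independently from $\Pi_\theta$. By the law of large numbers, as $\np\to\infty$,
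\begin{equation}\label{eq:lln}
J/\bar J\to a_\theta\quad\text{in probability.}
\end{equation}
Normalize $Q_\xi$, whose total mass will be at least $1$, and draw
\begin{equation}\label{eq:n}
n=\lfloor\bar J^{-1}\np^{1-1/k}\rfloor
\end{equation}
observations from it. The probability of each pair does not depend on $\xi$. Some pair receives more than $k$ observations with probability at most $\np(2nq)^{k+1}\lesssim\np^{-1/k}$. When this does not happen, the likelihood has degree at most $k$ in each variable $\xi_z$, so its prior mean does not depend on $\theta$. Hence
\begin{equation}\label{eq:tv}
\text{the laws of the sample for different $\theta$ are within $o(1)$ in total variation.}
\end{equation}

\subsection{Proof of Proposition \ref{prop:hard}}

Fix a base pair, a small $\eta$ and a large integer $I$, both depending on $\delta$. Let $\Theta=\{1/I,2/I,\dots,1\}$. Since $a>\kappa$, at least one of the following cases applies.

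\emph{Case 1: $a>m/(2m+2d)$.} Take $h_0=0$, so that $s=1$, and take $\bar J=H^{-2}\mathsf B^{-mH}$. Let $H\to\infty$. Attach the network to the circuit of Lemma \ref{lem:circuit}, and normalize the measures \eqref{eq:PQ}. The network has norm $O(1/H)$. So $P$ and all the $Q_\xi$ are within $\delta$ of the base pair when $\eta$ is small and $H$ is large.

Let $\omega=(\theta,\xi)$, with $\theta$ uniform on $\Theta$. Put $\tau_\omega(x)=\nabla\varphi(x+a_\theta\bar Jv(x))$ on $\Gc$, and extend it continuously. The numbers $a_\theta$ are distinct. So for $t=c'j$, with $c'>0$ small and independent of $H$, the values $\tau_\omega(x)$ for different $\theta$ are more than $4t$ apart on $\Gc$. By \eqref{eq:tv}, $\Psi\le1/I+o(1)$ on $\Gc$, and $P(\Gc)\to1$. By Lemma \ref{lem:glue}, \eqref{eq:lln} and $\mathsf E=o(j^2)$, the first term of \eqref{eq:hard} tends to $0$. The family is therefore $(n,t,\delta)$-hard for large $H$.

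Finally, $t=\bar J^{1/2+o(1)}$, and \eqref{eq:n} gives
\[
\frac{\log n}{\log(1/\bar J)}\longrightarrow1+\Bigl(1-\frac1k\Bigr)\frac{d}{m}\,\frac{\log M}{\log\mathsf B}.
\]
The limit approaches $(m+d)/m$ as $M,k\to\infty$. If $M$ and $k$ are fixed large enough at the start, then $t\ge n^{-a}$ for large $H$.

\emph{Case 2: $a>1/4$.} Take the circuit of Lemma \ref{lem:circuit} with $\bar J=n^{-1/2}/\log n$, and put $q=1/\log n$. For $\theta$ uniform on $\Theta$ and $J=\theta\bar J$, normalize the measures
\[
P=\mu+q\delta_{\xin}+q\delta_{\xout},\qquad Q_\theta=(\nabla\varphi)_\#\mu+(q-J)\delta_{\xin}+(q+J)\delta_{\xout}.
\]
The $\chi^2$ divergences between the targets are $O(\bar J^2/q)=o(1/n)$, so \eqref{eq:tv} holds. Use the coupling from (C3) and leave the added atoms in place. The total slack is $\mathsf E+O(qj^2)=o(j^2)$, so (C2) locates every optimal coupling to within $o(j)$ in $L^2$ on $\Gc$. We conclude as in Case 1, with $a_\theta$ replaced by $\theta$ and $t=c'j=n^{-1/4-o(1)}$.

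\emph{Case 3: $a>1/d$.} This is the standard local construction. Let $P=P_0$ and $s=n^{-1/d}/\log n$. Take the grid cubes $x_l+[0,s]^d$ contained in the $E_i$; they carry mass $1-o(1)$. Fix $\psi\in C_c^\infty((0,1)^d)$ with $\psi(x)=x_1$ on a subcube of volume $1-\eta$. Let the $\omega_l$ be independent and uniform on $\Theta$, and put
\[
\varphi_\omega(x)=\varphi(x)+c's^2\sum_l\omega_l\,\psi\Bigl(\frac{x-x_l}{s}\Bigr),\qquad\tau_\omega=\nabla\varphi_\omega,\qquad Q_\omega=(\tau_\omega)_\#P .
\]
For a small fixed $c'$, the function $\varphi_\omega$ is strongly convex. The map $\tau_\omega$ sends each grid cube onto its image under $\nabla\varphi$, and the change of variables formula gives $\|Q_\omega-Q_0\|<\delta$. The first term of \eqref{eq:hard} is zero.

The image of a given cube contains no observation with probability $1-o(1)$. In that case the posterior of $\omega_l$ is uniform. With $t=c's/(5I)\ge n^{-a}$, we get $\int\Psi\dd P\le1/I+\eta+o(1)<\delta$. \qed

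\subsection{Proof of Theorem \ref{thm:local} (ii)}

Take $\varphi=|x|^2/2$. We use a straight channel, whose potential difference $\bar u$ is only $J$. This allows the leaves to be much closer together.

Let $A\ge1$ be a constant, to be chosen depending only on $d$. For $\zeta\in[-\frac12,\frac12]^{d-1}$, let $\Xi_\zeta$ run at constant speed along three segments: from $\xin$ to $(-\frac12,\zeta)$ in time $A$, then to $(\frac12,\zeta)$ in time $1$, then to $\xout$ in time $A$. Define $Z$ and $\mu$ from these curves as in Lemma \ref{lem:circuit}. Then $\mu$ is Lebesgue measure on $2K$. Put $\Gc=K$, $v=e_1$ and
\[
u(x)=J\min\{1,(x_1+\tfrac12)_+\},\qquad b(x)=u(x)+\tfrac12J^2\,\one\{-\tfrac12-2J\le x_1\le\tfrac12\}.
\]
Condition (C1) holds with $\bar u=J$. Since $u$ is $J$-Lipschitz and constant on each side of the slab $\{|x_1|\le\frac12\}$, we have $\Gamma\ge0$. For $x\in K$ and $x'$ in the slab, $\Gamma=|x'-x-Je_1|^2/2$. For other $x'$ we have $|x'-x|\ge1/4$. So (C2) holds with an absolute constant when $\bar J$ is small.

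Shift the curves by time $J$. Apart from a set of mass $O(AJ)$ near the two ends of $2K$, where the slack is $O(J^2)$, the slack is zero in $2K$ and at most $C_dJ^2/A^2$ elsewhere. So (C3) holds with $\mathsf E=C_dJ^2/A+o(\bar J^2)$.

Let $H_1\to\infty$ and $\bar J=H_1^{-2}\mathsf B^{-mH_1}$. Let $h_0$ be the largest integer with $\mathsf B^{-2h_0}\ge8\bar J$, and put $H=h_0+H_1$. Attach the network of Lemma \ref{lem:network}; its norm is $O(1/H_1)$. Take $\theta$ uniform on $\{0,1\}$ and $n$ as in \eqref{eq:n}, and set
\[
\tau_\omega(x)=x+a_\theta\bar Je_1,\qquad t=a_1\bar J/10 .
\]
Since $a_1>2a_0$, the two values of $\tau_\omega(x)$ are more than $4t$ apart. So $\Psi\le\frac12+o(1)$ by \eqref{eq:tv}. After normalization, Lemma \ref{lem:glue} and \eqref{eq:lln} bound the first term of \eqref{eq:hard} by $(C_d/A+o(1))P(K)$. For $A=A(d)$ large, the family is $(n,t,\frac45P(K))$-hard on $K$.

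Now convolve all the measures with the uniform law on a very small ball. This leaves $P(K)$ unchanged. The resulting pairs belong to $\mathcal C(c)$ for some $c=c(d,m)$. By Lemma \ref{lem:hard}, every estimator satisfies, for one of these pairs,
\[
\Pr\bigl(X\in K,\ |\tilde T_n(X)-T_0(X)|>t\bigr)\ge\tfrac15P(K)\ge c_d>0 .
\]
Here $\mathsf B^H=\bar J^{-1/m-1/2+o(1)}$ and $\np\asymp M^{dH}$, so
\[
\frac{\log n}{\log(1/\bar J)}\longrightarrow1+\Bigl(1-\frac1k\Bigr)\Bigl(\frac dm+\frac d2\Bigr)\frac{\log M}{\log\mathsf B}.
\]
As $M,k\to\infty$, the limit approaches $(2m+2d+md)/(2m)$. So for $M$ and $k$ large, $t\ge n^{-a'}$ eventually, for some $a'<a$. Consecutive values of $n$ have bounded ratio, and a lower bound for one sample size also holds for smaller ones. The conclusion therefore holds for all large $n$. \qed

\end{document}
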